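# The Ramsey property does not need an inaccessible cardinal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that ZF + DC + "every set of reals is Ramsey" is equiconsistent with ZFC. This answers a question of Mathias, and the corresponding question of Brendle and Löwe on Laver measurability. In our model $\omega_1=\omega_1^L$, and some $\Delta^1_2$ sets fail to be measurable or to have the Baire property. In contrast, adding Ramsey uniformization to the theory raises its strength to an inaccessible.

## 1. Introduction

A set $\mathcal A\subseteq[\omega]^\omega$ is *Ramsey* if, for some infinite $H$, the set $[H]^\omega$ is contained in or disjoint from $\mathcal A$.

Mathias [Ma] showed that all sets are Ramsey in Solovay's model, which is built from an inaccessible cardinal. Shelah [Sh] proved that the inaccessible can be removed for the Baire property but not for Lebesgue measurability (see also [Ra]). Whether it is needed for the Ramsey property has remained open, even for projective sets; see [DK]. To my knowledge, the results without large cardinals stop at $\boldsymbol\Delta^1_3$, in work of Judah and Shelah [Ju, JS].

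Brendle and Löwe [BL] asked the same question for Laver measurability. Khomskii [Kh] showed that $\boldsymbol\Sigma^1_2$ measurability for Laver forcing along an analytic filter already needs an inaccessible. He also showed, following Miller, that measurability along an ultrafilter implies the Ramsey property. We build our model from ultrafilter-Laver trees.

**Theorem A.** Assume $\diamondsuit$. There is a ccc forcing of size $\aleph_1$, adding no Cohen or random reals, which forces that every subset of $[\omega]^\omega$ in $L(\mathbb R)$ is Ramsey.

**Corollary B.** Both of the following theories are equiconsistent with ZFC:

1. ZF + DC + every set of reals is Ramsey and Laver measurable.
2. ZFC + every projective set is Ramsey and Laver measurable.

To either theory one may add that $\omega_1=\omega_1^L$, that some $\Delta^1_2$ set is not Lebesgue measurable, and that some $\Delta^1_2$ set lacks the Baire property.

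*Proof.* Force over $L$, and for (1) pass to $L(\mathbb R)$. The increasing sequences from a homogeneous set form a Laver tree, so Laver measurability follows by [BL, Lemma 2.1]. There are no Cohen or random reals over $L$, which gives the irregular sets by [JS]. ∎

*Ramsey uniformization* [ST] says that every relation in $[\omega]^\omega\times\omega^\omega$ with full domain can be uniformized on some $[H]^\omega$. It holds in Solovay's model.

**Theorem C** (ZF + DC). If every set is Ramsey and Ramsey uniformization holds, then $\omega_1^{L[a]}<\omega_1$ for every real $a$. Hence this theory is equiconsistent with an inaccessible.

As in [Sh], we obtain homogeneity by amalgamating forcing notions. The new ingredient is a class of ultrafilters that has amalgamation and is rich enough to add Mathias-type reals repeatedly. Sections 3–6 construct this class, and Sections 7–8 carry out the forcing. We assume $\diamondsuit$ in Sections 3–8.

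## 2. Ultrafilter trees

Ultrafilters on sets always live on countable sets, and "most" refers to the ultrafilter at hand. We identify ultrafilters that correspond under a bijection between large sets. The symbol $\#$ denotes a fixed injection of the relevant countable set into $\omega$.

The image of $W$ under $f$ is $f(W)$. The *sum* $\sum_\lambda\nu_i$ consists of the sets of pairs whose $i$-th section lies in $\nu_i$ for $\lambda$-most $i$. If the $\nu_i$ live on disjoint subsets of one set, we identify the sum with $\lim_\lambda\nu_i$.

The first lemma is a standard separation argument, going back to Frolík [Fr].

**Lemma 1.** In the Stone space of a complete Boolean algebra, let $X=\{x_n:n<\omega\}$, where $b_n\in x_n$ and the $b_n$ are pairwise disjoint.

(a) If $M$ is countable and no member of $M$ contains any $b_n$, then $\overline M\cap\overline X=\overline{M\cap\overline X}$.

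(b) If $b_{q(k)}\in y_k$, the map $q$ is finite-to-one, and $\lim_\lambda y_k\in\overline X$, then $y_k=x_{q(k)}$ for most $k$.

*Proof.* (a) List $M\setminus\overline X$ as $(y_k)$. Choose $c_k\notin y_k$ belonging to every $x_n$. Then $\bigvee_n(b_n\wedge\bigwedge_{k\le n}c_k)$ belongs to every $x_n$ and to no $y_k$.

(b) Choose $c_n\le b_n$ in $x_n$ and in no $y_k\ne x_n$ with $q(k)=n$. Then $\bigvee_n c_n$ belongs to most $y_k$. ∎

A *tree* is a countable rooted tree $T$ of height $\omega$, with a nonprincipal ultrafilter $u_t$ on the set $\operatorname{succ}(t)$ of immediate successors of each node. The $u_t$ are its *steps*. A *forest* is a countable disjoint union of trees. We write $|t|$ for the level, $[t]$ for the cone $\{s:s\ge t\}$, and ${\uparrow}X$, ${\downarrow}X$ for upward and downward closure.

As in [Lo], call $O\subseteq T$ open if $t\in O$ implies $O\cap\operatorname{succ}(t)\in u_t$. A *subtree* is a convex open set with a least element, its root. Subtrees are clopen, and those with root $t$ form a neighbourhood base at $t$. A map $h$ into a compact Hausdorff space is continuous iff $h(t)=\lim_{u_t}h$ for all $t$.

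The closure of $X$ is obtained by transfinitely adding each node most of whose successors are already present. The stage at which a node enters is its *$X$-rank*. It follows that closures of open sets are open, so the clopen sets form a complete Boolean algebra $B(T)$. This algebra is $\sigma$-centered and completely generated by the cones. We regard $T$ as a subset of its Stone space $K(T)$.

**(T1) Antichains.** Induction on rank gives the following facts. If $t\in\overline X$, there is an antichain $F\subseteq X\cap[t]$ with $t\in\overline F$. For such an antichain,
$$u_t^F=\{A\subseteq F:t\in\overline A\}$$
is an ultrafilter converging to $t$, and it is a well-founded iterated sum of steps. Every ultrafilter that converges to $t$ and contains ${\uparrow}F$ projects to $u_t^F$.

A *front above $t$* is an antichain $F\subseteq[t]\setminus\{t\}$ with ${\uparrow}F$ dense in $[t]$. Then $t\in\overline F$ and ${\downarrow}F$ is nowhere dense. A dense set contains a front above every node.

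**(T2) Branches.** A *gauge* is a choice of sets $g_t\in u_t$. A branch *obeys* it if it passes from $t$ into $g_t$ at all but finitely many of its nodes $t$. "Almost every (a.e.) branch" means every branch obeying some fixed gauge. Countably many gauges can be merged diagonally, and each subtree has a branch obeying any given gauge.

(a) Given open sets $O_t\ni t$, a.e. branch stays in $O_t$ from $t$ on, for all but finitely many of its nodes $t$. To see this, use at $x$ the intersection of those $O_t$, $t\le x$, that contain $x$.

(b) Given $X$, a.e. branch is eventually inside or eventually outside $\operatorname{int}\overline X$, and it meets $X$ infinitely often exactly in the first case. Inside this clopen set, use a gauge decreasing positive $X$-ranks. Outside it, decrease the $(T\setminus\overline X)$-rank and then stay in $T\setminus\overline X$.

Thus $X$ is dense iff a.e. branch meets it infinitely often, and nowhere dense iff a.e. branch meets it finitely often. The same rank argument gives the usual genericity criterion: generic filters on $B(T)$ correspond to branches obeying all ground-model gauges. The filter consists of the clopen sets containing a tail of the branch.

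**(T3) Covers.** A *cover* is a map of trees $\rho:Z\to T$ that sends each $\operatorname{succ}(z)$ finite-to-one into $\operatorname{succ}(\rho z)$, with $\rho(u_z)=u_{\rho z}$. The root may go to any node. Covers are finite-to-one, continuous and open, and they compose.

If $N\subseteq Z$ is nowhere dense, each $z$ has a neighbourhood $O$ with $\rho[N\cap O]$ nowhere dense. Indeed, choose a subtree $O$ in which the $(Z\setminus\overline N)$-rank decreases to $0$ and stays there. Then $O\cap\overline N$ is a well-founded tree. By König's lemma, every branch of $T$ meets its image finitely often.

## 3. Clocks

**Definition.** A *clock* on $T$ is a filter $\mathcal W$ of dense sets, containing all complements of nowhere dense sets, such that:

- **(C1)** Given $E_t\in\mathcal W$ for $t\in T$, there is $E\in\mathcal W$ such that, on a.e. branch, all but finitely many pairs $t<e$ of consecutive members of $E$ satisfy $e\in E_t$.
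- **(C2)** Given a cover $\rho:Z\to T$ and $c\in2^Z$, there is $E\in\mathcal W$ such that, on a.e. branch of $Z$, the map $c$ is eventually constant along $\rho^{-1}E$.

Informally, a clock names a selective ultrafilter on the generic branch that still generates an ultrafilter in every cover.

By (C2) and (T2b), every subset of $T$ agrees with a clopen set on some member of $\mathcal W$. So for $\zeta\in K(T)$, the family $\mathcal W\cup\zeta$ generates an ultrafilter $w(\zeta)$ on $T$. The map $w$ is continuous and injective. For nodes we write $w_t$ and call it a *loop*. It converges to $t$, and $w_t=\sum_{s\to u_t^F}w_s$ for every antichain $F$ as in (T1).

**Lemma 2.** Every tree carries a clock.

*Proof.* A *rule* $R$ assigns to each $t$ a front $R_t$ above $t$. Its *chain* is $\bigcup_nL_n$, where $L_0$ consists of the root and $L_{n+1}=\bigcup_{t\in L_n}R_t$. Chains are dense.

We construct chains $E_\delta$, $\delta<\omega_1$, decreasing modulo nowhere dense sets. By CH, enumerate in type $\omega_1$ the pairs $(t,F)$ with $F$ a front above $t$. At stage $\delta$, write $\delta$ as an increasing union of finite sets $a_n$ and choose
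$$R_t\subseteq\bigcap_{\alpha\in a_{|t|}}E_\alpha .$$
Whenever possible, take $(t,R_t)$ from the set guessed by $\diamondsuit$ at $\delta$. Let $E_\delta$ be the chain of $R$.

Let $\mathcal W$ be generated by these chains and the complements of nowhere dense sets. It has the following property.

> $(\ast)$ Suppose that each $\mathcal B_t$ is a family of fronts above $t$ containing a subset of every member of $\mathcal W$. Then some rule with all $R_t\in\mathcal B_t$ has its chain in $\mathcal W$.

Indeed, for club many $\delta$, suitable fronts for all $t$ and all finite subsets of $\delta$ occur before $\delta$ in the enumeration. At some such $\delta$ the family is guessed correctly.

Property $(\ast)$ gives (C1). For (C2), let rules act on $2^Z$: the value $(Rc)(z)$ is the limit of $c$ along $u_z^F$, where $F=[z]\cap\rho^{-1}R_{\rho z}$. Let $\mathcal R_E$ be the set of operators of rules whose fronts lie in $E$. It is closed under composition. Put
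$$\mathcal E=\bigcap_{E\in\mathcal W}\overline{\mathcal R_E}\subseteq(2^Z)^{2^Z}.$$
This set is compact and nonempty.

The value $(Rc)(z)$ depends only on $c$ and $R_{\rho z}$, and $\rho$ has finite fibres. We can therefore choose the fronts separately for each $t$. So, given $p\in\mathcal E$, $E\in\mathcal W$ and finitely many $c$, some member of $\mathcal R_E$ agrees with $p$ exactly on those $c$. It follows that $\mathcal E$ is closed under composition. Since $p\mapsto p\circ q$ is continuous, the Ellis–Numakura lemma gives an idempotent $p\in\mathcal E$.

Given $c$, put $c'=pc$, so that $pc'=c'$. By $(\ast)$ there is a rule with $Rc=Rc'=c'$ whose chain $E$ is in $\mathcal W$. By (T2a), on a.e. branch of $Z$, almost all consecutive $z<z'$ in $\rho^{-1}E$ satisfy $c(z')=c'(z')=c'(z)$. This proves (C2). ∎

**Lemma 3 (pullback).** Let $\rho:Z\to T$ be a cover and $\mathcal W$ a clock on $T$. The sets $\rho^{-1}E\setminus N$, for $E\in\mathcal W$ and $N$ nowhere dense, generate a clock on $Z$. Its loop at $z$ is the only ultrafilter that converges to $z$ and has image $w_{\rho z}$.

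*Proof.* (C2) holds because covers compose. For (C1), let sets $\rho^{-1}E_z\setminus N_z$ be given, and choose $O_z$ by (T3). Apply (C1) on $T$ to the sets
$$\bigcap_{\rho z=t}\bigl(E_z\setminus\rho[N_z\cap O_z]\bigr).$$
The preimage of the resulting set works, by (T2a). Finally, an ultrafilter that converges to $z$ and has image $w_{\rho z}$ contains no nowhere dense set, by (T3). So it contains the new clock. ∎

In particular, clocks restrict to subtrees without changing the loops.

For $E\in\mathcal W$ and non-minimal $e\in E$, let $e^-$ be the preceding member of $E$. For $t\in E$ put
$$F_t=\{e\in E:e^-=t\},\qquad \nu_t=u_t^{F_t}.$$
The $F_t$ are disjoint fronts.

**Lemma 4 (shift).**

(a) The image $\mathcal W^E$ of $\mathcal W$ under $e\mapsto e^-$ is a clock, and $w(\zeta)=\sum_{t\to w^E(\zeta)}\nu_t$.

(b) Given countable families $\mathcal A_t\subseteq w_t$, one can choose $E$ so that $\mathcal A_t\subseteq\nu_t$ for all $t\in E$ outside a nowhere dense set.

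*Proof.* (a) For $D\subseteq E$ put $D^-=\{t\in E:D\cap F_t\in\nu_t\}$. By (T2a), on a.e. branch, almost all $e\in E$ satisfy
$$e\in D\iff e^-\in D^-.$$
So $D\mapsto D^-$ preserves density and nowhere density, and $\mathcal W^E$ is generated by the sets $D^-$ with $D\in\mathcal W$, $D\subseteq E$.

To verify (C1) for sets $D_t^-$, apply it in $\mathcal W$ to $E_e=D_{e^-}$ and shift the result. To verify (C2) for $c$, apply it to $z\mapsto c(z^-)$, with predecessors taken in $\rho^{-1}E$, and shift the result.

For clopen $O$, the statements $e\in O$ and $e^-\in O$ agree outside a nowhere dense set. Hence $e\mapsto e^-$ sends $w(\zeta)$ to $w^E(\zeta)$. The displayed equivalence now gives the sum formula.

(b) List $\mathcal A_t$ as $(X_n)$. Let $A_t$ consist of those $e$ above some $t'\in\operatorname{succ}(t)$ such that $e\in X_n$ whenever $n\le\#t'$ and $X_n\in w_{t'}$. Then $A_t\in w_t$, so $A_t$ contains the intersection of a member of $\mathcal W$ with a neighbourhood of $t$.

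By (C1) and (T2a), choose $E$ so that $D=\{e\in E:e\notin A_{e^-}\}$ is nowhere dense. For $t\in E\setminus D^-$ we have $A_t\in\nu_t$. Since $\nu_t$ projects to $u_t$, every $X_n$ belongs to $\nu_t$. ∎

## 4. Good ultrafilters

Fix a selective ultrafilter $U$. The *good* ultrafilters and their ordinal *ranks* are defined recursively. Principal ultrafilters and $U$ have rank $0$. An ultrafilter is also good, of rank at most $\alpha$, if it is either

- a sum $\sum_\lambda\nu_i$ with $\lambda$ and all $\nu_i$ good of rank $<\alpha$, or
- a loop of a clock on a tree all of whose ultrafilters $u_t^F$ are good of rank $<\alpha$.

A tree or forest is *good* if its steps are good. By (T1), all loops on a good tree are good.

**Lemma 5.** Let $W$ be good and $f$ a function on its underlying set.

(a) If $W$ has positive rank, it is a sum $\sum_\lambda\nu_i$ of good ultrafilters such that either

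- (i) $\lambda$ has smaller rank and $f$ is constant modulo each $\nu_i$, or
- (ii) each $\nu_i$ has smaller rank and $f$ is nonconstant modulo each $\nu_i$.

(b) (*Splitting along $f$.*) $W$ is a sum $\sum_\lambda\nu_k$ of good ultrafilters such that $f$ has a constant value $q(k)$ modulo $\nu_k$, and $q$ is finite-to-one.

*Proof.* (a) This is clear for sums, so let $W=w_r$. If $r$ is in the closure of $\{t:f\text{ is constant modulo }w_t\}$, then (T1) gives (i).

Otherwise, for $t$ near $r$, the loop $w_t$ contains the complement of every fibre of $f$. Lemma 4 then gives (ii).

(b) Induct on rank. In rank $0$, the function $f$ is constant or injective on a large set. In case (i), split $\lambda$ and regroup. In case (ii), split each $\nu_i$, with values $q_i(k)$. Discard the $k$ with $\#q_i(k)\le\#i$ and use the pairs $(i,k)$ as indices. ∎

Suppose $\pi(W)=\pi'(W')$. A *joint* of $(W,\pi)$ and $(W',\pi')$ is a good ultrafilter $J$ with maps $f,f'$ such that
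$$f(J)=W,\qquad f'(J)=W',\qquad \pi f=\pi'f'\ \text{ modulo }J.$$
For good $W$, call $(W,\pi)$ *amalgamable* if it has a joint with every such $(W',\pi')$ with $W'$ good. It then also has joints when $W'$ is merely an image of a good ultrafilter.

A good ultrafilter $a$ is a *base* if every good $(W,\pi)$ with $\pi(W)=a$ is amalgamable. An ultrafilter is *stable* if it is not in the closure of a countable set of non-bases. A stable ultrafilter is thus a base, and it is not in the closure of a countable set of non-stable ultrafilters. Our goal is to show that all good ultrafilters are stable.

**Lemma 6.** All ultrafilters in this statement are good.

(a) If $(W,\pi g)$ is amalgamable, so is $(g(W),\pi)$.

(b) If $(\lambda,\theta)$ is amalgamable, so is $\sum_\lambda\nu_i$ with the map $(i,x)\mapsto\theta(i)$.

(c) Suppose $\pi(W)=\sum_a a_n$, where the $a_n$ are bases. If $W$ with the first coordinate of $\pi$ is amalgamable, so is $(W,\pi)$. In particular, sums of bases over a base are bases.

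*Proof.* Part (a) is immediate. For (b), replace a joint $J$ by $\sum_{j\to J}\nu_{f(j)}$.

For (c), split $W=\sum_\lambda\nu_k$ and $W'=\sum_{\lambda'}\nu'_l$ along the first coordinates of $\pi$ and $\pi'$. By Lemma 1(b), $\pi(\nu_k)=a_{q(k)}$ for most $k$, and similarly for $W'$. By (a), there is a joint $J$ of $(\lambda,q)$ and $(\lambda',q')$. For most $j$, choose a joint $J_j$ of $\nu_{f(j)}$ and $\nu'_{f'(j)}$. Then $\sum_JJ_j$ is the required joint. ∎

**Lemma 7.** Ultrafilters of rank $0$ are stable. If $a$ and all $a_n$ are stable, so is $\sum_a a_n$.

*Proof.* Principal ultrafilters are isolated, and over them $\sum_WW'$ is a joint.

Suppose $\pi(W)=U$, and induct on the rank of $W$. In rank $0$, the map $\pi$ is an isomorphism. Otherwise apply Lemma 5(a). In case (i), use induction and Lemma 6(b). In case (ii), $U$ is the limit of the nonprincipal ultrafilters $\pi(\nu_i)$. Since $U$ is a P-point, most of them equal $U$, and we sum the joints given by induction. So $U$ is a base, and being a P-point it is stable.

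Now let $M$ be a countable set of non-bases. Choose a set in each $a_n$ that belongs to no member of $M$. The union of these sets separates $\sum_a a_n$ from the members of $M$ that live on one column. Among the other members, by Lemma 1(a), only those of the form $\sum_\mu a_n$ matter. By Lemma 6(c) these $\mu$ are non-bases, so they do not accumulate at $a$. ∎

## 5. Lifting

A point of $K(T)$, or an ultrafilter on $T$, contains the cones along some chain of nodes. If this chain has a last element, we call it the *stem*.

For nonprincipal $\mu$ on $\operatorname{succ}(t)$, the *position* $\langle t,\mu\rangle$ is $\lim_{t'\to\mu}t'\in K(T)$. It has stem $t$, and the node $t$ itself is $\langle t,u_t\rangle$. The position is *stable* if $\mu$ is. A tree is *stable* if all its steps are.

To *re-root* at $\langle t,\mu\rangle$, replace $T$ by $[t]$ and $u_t$ by $\mu$. This changes neither the algebra below $[t]$ nor the positions there, and $\langle t,\mu\rangle$ becomes the root. A clock restricts to a clock on the new tree, with the same map $w$. To check (C2), treat separately the cones at the successors of the root of a cover, and combine the resulting sets by (C1).

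**Lemma 8.** If $\lim_\lambda\zeta_i$ is a position, then most $\zeta_i$ are positions. If both $T$ and this position are stable, then most $\zeta_i$ are stable positions.

*Proof.* Re-root at the limit. Let $M$ be a countable set containing no positions (respectively, no stable positions), and let $M_t$ consist of its members with stem $t$. By Lemma 1(a), and stability in the second case, $t\notin\overline{M_t}$. Choose a subtree $O_t$ with root $t$ that belongs to no member of $M_t$.

The members of $M$ without a stem determine branches $b_0,b_1,\dots$. Remove from $O_t$ the cones at those successors of $t$ that lie on $b_0,\dots,b_{|t|}$. The diagonal subtree
$$O=\{x:x\in O_t\text{ for all }t\le x\}$$
contains the root and belongs to no member of $M$. ∎

A *presentation* of a point $\xi$ is an expression $\xi=\lim_\lambda\xi_i$ with $\lambda$ good. A *bundle over $T$* consists of a continuous map $p:K\to K(T)$, with $K$ compact Hausdorff, and a set $\Sigma\subseteq K$ such that:

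- $\Sigma$ is closed under limits along good ultrafilters;
- every $\xi\in\Sigma$ over a position $\langle t,\mu\rangle$ has a presentation by points of $\Sigma$ over successors of $t$.

For a good forest $S$, let $\Sigma(S)\subseteq K(S)$ be the set of points that have a presentation by nodes.

**Lemma 9.** The following are bundles.

(a) $(K(S),\Sigma(S),p)$, where $S$ is good, $p:K(S)\to K(T)$ is continuous, and for each $n$ the nodes whose image contains a cone of level $n$ are dense in $S$.

(b) Given a clock on $T$ and a map $\pi:I\to T$, the space $K=\{\mu\in\beta I:\pi(\mu)\in w[K(T)]\}$, with $p=w^{-1}\pi$. Here $\Sigma$ consists of the members of $K$ that are images of good ultrafilters.

*Proof.* Closure under limits follows from closure under sums.

In (a), let $\xi$ lie over $\langle t,\mu\rangle$. By (T1), present $\xi$ by nodes $s_j$ such that $p(s_j)$ contains a cone $[t_j]$ with $t_j\in\operatorname{succ}(t)$. Split along $j\mapsto t_j$, and put $\xi_k=\lim_{\nu_k}s_j$. By Lemma 1(b), $p(\xi_k)=q(k)$ for most $k$.

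In (b), split along the successor of $t$ below the value of $\pi$. Then apply Lemma 1(b) to the points $w_{t'}$, $t'\in\operatorname{succ}(t)$. ∎

A presentation $p(\xi)=\lim_\lambda\zeta_i$ *lifts at $\xi\in\Sigma$* if there are a presentation $\xi=\lim_{\tilde\lambda}\xi_k$ in $\Sigma$ and a map $q$ with
$$q(\tilde\lambda)=\lambda,\qquad p(\xi_k)=\zeta_{q(k)}.$$
By splitting along $q$ and taking limits over the summands, we can make $q$ finite-to-one.

**Lemma 10 (lifting).** In a bundle over a stable tree, every presentation $\zeta=\lim_\lambda\zeta_i$ of a stable position lifts at every $\xi\in\Sigma$ over $\zeta$.

*Proof.* Say that a presentation *lifts* if it lifts at every such $\xi$. Write $\zeta=\langle s,\mu\rangle$. By Lemma 8, we may assume that the terms of every presentation below are stable positions.

*One-step presentations lift.* Suppose each $\zeta_i$ has stem $s$ or is a successor of $s$. Then $\zeta_i$ corresponds to a good ultrafilter $\mu_i$ on $\operatorname{succ}(s)$, and $\lim_\lambda\mu_i=\mu$. Present $\xi=\lim_W\xi_j$ by points over successors of $s$.

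Both $W$ and $\sum_\lambda\mu_i$ map onto the base $\mu$. Take a joint and split it along $i$. By Lemma 1(b), most summands $\nu_k$ map onto $\mu_{q(k)}$. The limits of the $\xi_j$ along these summands give the lift.

*Lifts compose.* Suppose $\lambda=\sum_{\lambda'}\lambda_n$, and put $\zeta'_n=\lim_{\lambda_n}\zeta_i$. If $(\lambda',\zeta'_n)$ lifts and most $(\lambda_n,\zeta_i)$ lift, then summing the lifts gives a lift of $(\lambda,\zeta_i)$.

Now induct on the rank of $\lambda$. The principal case is trivial, and the sum case follows by composition. Let $\lambda=U$. Either most $\zeta_i$ have stem $s$, or most contain a cone $[s_i]$ with $s_i\in\operatorname{succ}(s)$. In the second case $i\mapsto s_i$ is injective on a large set, so $\zeta_i=s_i$ for most $i$ by Lemma 1(b). In both cases the presentation is one-step.

Finally let $\lambda=v_r$ be a loop of a clock $\mathcal V$ on a tree $S$ whose ultrafilters $u_t^F$ have smaller rank. Put $h(t)=\lim_{e\to v_t}\zeta_e$. This map is continuous. Passing to a subtree, assume that each $h(t)$ is a stable position, with stem $\sigma(t)$.

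By induction and composition, the set of $t$ for which $(v_t,\zeta_e)$ lifts is closed. So, for a contradiction, we may assume that it is empty.

For $E\in\mathcal V$, write $v_r=\sum_{v_r^E}\nu_t$ and $\zeta'_t=\lim_{\nu_t}\zeta_e$. The $\nu_t$ have smaller rank. It therefore suffices to lift $(v_r^E,\zeta'_t)$ for some $E$ and some $r\in S$. By Lemma 4(b), we can arrange that $\zeta'_t$ has stem $\sigma(t)$ for most $t$.

If $\sigma$ is constant on a nonempty open set, take $r$ in that set. The presentation is then one-step.

Otherwise, choose antichains $G_t\subseteq[t]$ with $t\in\overline{G_t}$ and $\sigma(x)>\sigma(t)$ for $x\in G_t$. In Lemma 4(b), also require $\nu_t$ to contain
$$\{e:\exists x\in G_t\ (x\le e\text{ and }[\sigma(x)]\in\zeta_e)\}\in v_t.$$
Both $\nu_t$ and $v_t$ project to $u_t^{G_t}$. So $\zeta'_t$ and $h(t)$ induce the same ultrafilter on $\operatorname{succ}(\sigma(t))$. Since both are positions, $\zeta'_t=h(t)$ for most $t$.

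Let $\xi$ lie over $h(r)$. By induction, each presentation $h(t)=\lim_{u_t}h$ has finite-to-one lifts. Iterating them from $\xi$ gives a good tree $Z$, a cover $\rho:Z\to S$, and continuous labels $\xi(z)\in\Sigma$ over $h(\rho z)$. Pull $\mathcal V^E$ back to $Z$. Its loop at the root is good, converges to the root, and maps onto $v_r^E$. This is the required lift. ∎

## 6. All good ultrafilters are bases

For a clock on a stable tree, a *state* is an ultrafilter $w(\zeta)$ with $\zeta$ a stable position. States are good, being sums of loops.

**Lemma 11.** If a state $w(\zeta)$ equals $\lim_\lambda\mu_i$, for any $\lambda$, then one of the following holds.

- **(α)** Most $\mu_i$ are states.
- **(β)** There are $E\in\mathcal W$ and nodes $\theta(i)\in E$ with $F_{\theta(i)}\in\mu_i$ for most $i$. In this case $\theta(\lambda)=w^E(\zeta)$.

*Proof.* Re-root at $\zeta$, and let $M$ be the set of non-states among the $\mu_i$. Apply Lemma 1(a) to the points $w_{s'}$, $s'\in\operatorname{succ}(s)$. Since $u_s$ is stable, there is $A_s\in w_s$ belonging to no member of $M$ with stem $s$.

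Choose subtrees $O_s\subseteq\{t:A_s\in w_t\}$ with root $s$. As in Lemma 8, form a diagonal subtree $O$ belonging to no stemless member of $M$. For $t\in O$ we have $A_s\in w_t$ for all $s\le t$. So Lemma 4 gives $E$ such that
$$X=\{e\in E\cap O:e\in A_s\text{ for all }s\le e^-\}\in w(\zeta).$$
If $\mu\in M$ contains $X$, it has a stem $s$. Then $\mu$-most $e$ satisfy $e\ge s$ and $e\notin A_s$, and hence $e^-<s$. This leaves finitely many values for $e^-$, so $\mu$ contains some $F_t$. Since most $\mu_i$ contain $X$, the lemma follows. ∎

**Proposition 12.** Every state is a base.

*Proof.* We show that $(W,\pi)$ is amalgamable whenever $W$ is good and $\pi(W)=w(\zeta)$ is a state. We induct on the rank of $W$, simultaneously for all stable trees, clocks and stable positions. Rank $0$ cannot occur, because a state is neither principal nor a P-point.

Suppose $W=\sum_\lambda\nu_i$ is a sum of good ultrafilters, and apply Lemma 11 to $\mu_i=\pi(\nu_i)$. We first prove the following.

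> $(\dagger)$ The pair $(W,\pi)$ is amalgamable if either (α) holds and most $(\nu_i,\pi)$ are amalgamable, or (β) holds and $(\lambda,\theta)$ is amalgamable.

In case (β), use Lemma 6(b) and (c) with the decomposition of $w(\zeta)$ in Lemma 4(a). Its summands are stable by Lemma 7.

In case (α), write $\pi(\nu_i)=w(\zeta_i)$, so that $\zeta=\lim_\lambda\zeta_i$. Given $(W',\pi')$, lift this presentation at $W'$ in the bundle of Lemma 9(b). We get $W'=\lim_{\tilde\lambda}W'_k$ with $\pi'(W'_k)=\pi(\nu_{q(k)})$. Now sum joints of $\nu_{q(k)}$ and $W'_k$ over $\tilde\lambda$. This proves $(\dagger)$.

By induction, $(\dagger)$ settles the case where $W$ is a sum of ultrafilters of smaller rank. So let $W$ be a loop of a clock $\mathcal V$ on a tree $S$ whose ultrafilters $u_t^F$ have smaller rank.

Call $t\in S$ *bad* if $\pi(v_t)$ is a state and $(v_t,\pi)$ is not amalgamable. Applying $(\dagger)$ and induction to $v_t=\sum_{u_t}v_{t'}$ shows that the bad nodes form an open set. For a contradiction, we may thus assume that all nodes are bad.

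Write $\pi(v_t)=w(h(t))$, and let $\sigma(t)$ be the stem of $h(t)$. The map $h:S\to K(T)$ is continuous. Passing to a subtree, assume that $\sigma$ is monotone. We will reduce the problem to a pulled-back loop, which is amalgamable by uniqueness.

*Step 1: every shift falls under (β).* Let $r\in S$ and $D\in\mathcal V$, and consider $v_r=\sum_{v_r^D}\nu_t$. The $\nu_t$ have smaller rank. By $(\dagger)$, alternative (β) holds and $(v_r^D,\theta)$ is not amalgamable.

By Lemma 4(b), we can choose $D$ so that $\pi(\nu_t)$ has stem $\sigma(t)$ for most $t$. Then $\theta(t)\le\sigma(t)$ for most $t$. Since $\theta(v_r^D)$ is nonprincipal, $\sigma$ is not constant near $r$. As $r$ was arbitrary, each set $\{t:|\sigma(t)|\ge n\}$ is dense.

*Step 2: slow nodes.* Call $t$ *slow* if ${\downarrow}\sigma[X]$ is nowhere dense for some $X\in u_t$. We claim that the non-slow nodes form a nowhere dense set.

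Otherwise pass to a subtree in which they are dense. Choose antichains $G_t\subseteq[t]$ of non-slow nodes with $t\in\overline{G_t}$. Let $G_t^+$ be the set of successors of members of $G_t$. Then
$$A_t=\{e:\exists x\in G_t^+\ (x\le e\text{ and }\sigma(x)\le\pi(e))\}\in v_t.$$
By Lemma 4(b) and Step 1, for some shift and some $t$ we have $A_t\in\nu_t$, while $\pi(\nu_t)$ contains a front $F$. By (T1), $\sigma(x)\in{\downarrow}F$ for $u_t^{G_t^+}$-most $x$. So some member of $G_t$ is slow, a contradiction.

Pass to a subtree, with root $r$, in which ${\downarrow}\sigma[\operatorname{succ}(t)]$ is nowhere dense for every $t$.

*Step 3: normalization.* Apply Step 1 at $r$, and re-root $T$ at $h(r)$, calling the new root $o$. We obtain clocks $\mathcal V'$ on $S$ and $\mathcal W'$ on $T$, and a map $\theta$, with these properties:

- $\theta(v'_r)=w'_o$;
- $\theta(e)\le\sigma(e)$ for $v'_r$-most $e$;
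- $(v'_r,\theta)$ is not amalgamable.

For all $t$ near $r$, the map $\theta$ is nonconstant modulo $v'_t$. Otherwise it would factor through some $u_r^F$, and induction and Lemma 6(b) would make $(v'_r,\theta)$ amalgamable. Restrict $S$ accordingly.

Apply (C1) and (T2a) to the sets $\{e:\#\theta(e)>\#\theta(t)\}\in v'_t$. This gives a member of $\mathcal V'$ along which $\#\theta$ is eventually strictly increasing on a.e. branch. Keep only the nodes at which its value exceeds all earlier values. We obtain $D_0\in v'_r$ such that $\theta$ is injective on each linearly ordered subset of $D_0$, and $o\le\theta(e)\le\sigma(e)$ on $D_0$.

*Step 4: a cover of $T$ that runs through $S$.* By Step 1 and Lemma 9(a), the extension of $h$ to $K(S)$ is a bundle. Start from $r$ and repeatedly use the bundle property and splitting. This gives a good tree $Z$, a cover $\rho:Z\to T$, and continuous labels $\xi(z)\in\Sigma(S)$ with $h(\xi(z))=\rho z$. The root is labelled $r$.

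By Lemma 8, we may shrink $Z$, keeping its root, so that each $\xi(z)$ is a position. Let $\tau(z)$ be its stem, and shrink further so that $\tau$ is monotone. Note that
$$e\le\tau(z)\quad\text{implies}\quad\sigma(e)\le\rho z.\tag{1}$$

If $\tau(z)=t$, then $\rho z$ is a limit of points $h(t')$ with $t'\in\operatorname{succ}(t)$. Hence $\rho z\in{\downarrow}\sigma[\operatorname{succ}(t)]$. Since $\rho$ is open, Step 2 shows that $\tau$ is constant on no nonempty open set. So for a.e. branch $b$ of $Z$, the nodes $\tau[b]$ determine a branch $\hat b$ of $S$.

Moreover, given a gauge $g$ on $S$, the branch $\hat b$ obeys $g$ for a.e. $b$. Indeed, let $C_t$ be the join, over $t'\in\operatorname{succ}(t)$, of the subtrees that start at $t'$ and follow $g$. Every position with stem $t$ contains $C_t$. Now apply (T2a) to the neighbourhoods $\{z':C_{\tau(z)}\in\xi(z')\}$ of the nodes $z$.

*Step 5: recovering $v'_r$.* Let $\tilde w$ be the loop at the root of the pullback of $\mathcal W'$ to $Z$. For $D\subseteq D_0$, put
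$$X_z(D)=\{z'\ge z:\exists e\in D\ (e\le\tau(z')\text{ and }\theta(e)=\rho z)\},\qquad D^*=\{z:z\in\overline{X_z(D)}\}.$$
The sets $X_z(D)$ are open. We claim that $D\in v'_r$ implies $D^*\in\tilde w$.

Otherwise $D^*\cap O\cap\rho^{-1}E$ is nowhere dense for some $E\in\mathcal W'$ and some neighbourhood $O$ of the root. The set $D\cap\theta^{-1}E$ belongs to $v'_r$, so it is dense in a subtree $S'$ with root $r$.

Consider a.e. branch $b$ inside $O\cap\{z:S'\in\xi(z)\}$. The branch $\hat b$ lies in $S'$, and by Step 4 it contains infinitely many $e\in D\cap\theta^{-1}E$. By (1), each such $e$ has $\theta(e)=\rho z$ for some $z\in b$. Distinct $e$ give distinct $z$.

For each of these $z$, a tail of $b$ lies in $X_z(D)$. If $z\notin D^*$, then $z$ has a neighbourhood missing $X_z(D)$, and by (T2a) this happens only finitely often. So $b$ meets $D^*\cap O\cap\rho^{-1}E$ infinitely often. This contradiction proves the claim.

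For $z\in D_0^*$ choose an antichain $H_z\subseteq X_z(D_0)$ with $z\in\overline{H_z}$. The ultrafilter $J=\sum_{\tilde w}u_z^{H_z}$ is good. Let $e(z,z')\in D_0$ be the unique witness to $z'\in X_z(D_0)$.

The open sets $X_z(D)$ and $X_z(D_0\setminus D)$ are disjoint, so their closures are disjoint. The claim therefore gives $e(J)=v'_r$. Also $\theta(e(z,z'))=\rho z$. By Lemma 6(a) and (b), we reach a contradiction once we show that $(\tilde w,\rho)$ is amalgamable.

*Step 6: amalgamating $\tilde w$.* Let $W'$ be good with $\pi'(W')=w'_o$. The nodes $\pi'(j)$ present $o$. Lift this presentation at the root of $Z$, in the bundle $K(Z)\to K(T)$. We get $\tilde\lambda$, $q$, and points $\xi_k$ over $\pi'(q(k))$.

Since $\rho$ is finite-to-one, $\xi_k$ contains a cone $[z_k]$ with $\rho z_k=\pi'(q(k))$. The $\xi_k$ converge to the root, hence so do the $z_k$. By Lemma 3, the map $k\mapsto z_k$ sends $\tilde\lambda$ to $\tilde w$. Thus $\tilde\lambda$ is a joint. ∎

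**Theorem 13.** Every good ultrafilter is stable.

*Proof.* Induct on rank. By Lemma 7, it remains to consider a loop $w_t$ on a stable tree. Suppose that it is a limit of countably many non-bases $\mu_i$. By Proposition 12 and Lemma 11, we may assume that each $\mu_i$ lives on one front $F_s$ of a fixed shift.

Each $\nu_s$ is stable, so choose $C_s\subseteq F_s$ in $\nu_s$ and in no $\mu_i$. Then $\bigcup_sC_s$ belongs to $w_t$ and to no $\mu_i$, a contradiction. ∎

In particular, Lemma 10 applies over every good forest.

## 7. Good algebras

A *good algebra* is an algebra $B(T)$ with $T$ a good forest. Good algebras are ccc, have size $\aleph_1$, and are countably completely generated. They are closed under finite products and under restriction to a nonzero element.

A presentation $\xi=\lim_\lambda\xi_k$ in $K(S)$ is *remote* if, for each maximal antichain $A$ of $B(S)$, most $\xi_k$ contain a member of $A$.

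**Lemma 14.** Let $p:K(S)\to K(T)$ be dual to a complete embedding of good algebras. Let $\Sigma^\circ$ be the set of points of $\Sigma(S)$ over nodes of $T$. Then every point of $\Sigma(S)$ has a remote presentation in $\Sigma^\circ$, and $p[\Sigma^\circ]$ is dense and open in $T$.

*Proof.* Lemma 9(a) applies to $p$, by completeness. The set of nodes of $S$ that have a presentation in $\Sigma^\circ$ is closed. Suppose that its complement $\{s_n:n<\omega\}$ is nonempty.

For each $l\ge n$, use (T1) and splitting to present $s_n$ by points $\xi_k\in\Sigma(S)$ with $[t_k]\in p(\xi_k)$, where $|t_k|=l$ and $k\mapsto t_k$ is finite-to-one. By the choice of $s_n$, we may assume that $p(\xi_k)\ne t_k$ for all $k$.

Each $t\in T$ occurs only finitely often in all these presentations together. Choose a subtree $O_t$ with root $t$ that belongs to none of the corresponding points $p(\xi_k)$. Then $b_l=\bigvee_{|t|=l}O_t$ is not in $p(s_n)$ for $l\ge n$.

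However, $\bigvee_m\bigwedge_{l\ge m}b_l=1$ by (T2a). The embedding is complete and $\{s_n:n<\omega\}$ is open, so some $p(s_n)$ contains some $\bigwedge_{l\ge m}b_l$. This is a contradiction.

Now, given $\xi\in\Sigma(S)$, present it by nodes $s$. Present each $s$ by a loop $w_s$, using Lemma 2, and present each resulting node in $\Sigma^\circ$. The sum is remote, because loops contain all dense open sets.

Finally, $p[\Sigma^\circ]$ is open by the bundle property. It is dense because $\Sigma^\circ$ is dense and $p$ is onto. ∎

**Proposition 15 (amalgamation).** Let $B(T)\to B(S_i)$, $i=1,2$, be complete embeddings of good algebras. Then there are complete embeddings of the $B(S_i)$ into one good algebra that agree on $B(T)$.

*Proof.* Let $Q$ be the set of pairs in $\Sigma_1^\circ\times\Sigma_2^\circ$ lying over the same node. For either $i$, each pair in $Q$ has a presentation in $Q$ whose $i$-th coordinate is remote. To find it, apply Lemma 14 to that coordinate, project to $T$, and lift to the other coordinate by Lemma 10.

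Build a good forest $R$ labelled by $Q$. Use these presentations as its steps, alternating $i$ from level to level. The labels give continuous maps $R\to K(S_i)$, and hence homomorphisms $B(S_i)\to B(R)$ that agree on $B(T)$. By remoteness they send maximal antichains to predense sets, so they are complete.

They are injective provided the labels of the roots have dense projections to both $K(S_i)$. For each node of $S_1$, take a remote presentation in $\Sigma_1^\circ$. Most of its terms lie over the dense open set $p_2[\Sigma_2^\circ]$, and so extend to pairs in $Q$. Do the same for $S_2$, and use these countably many pairs as roots. ∎

**Proposition 16 (limits).** Let $B_0\subseteq B_1\subseteq\cdots$ be good algebras with complete inclusions, and let $A$ be a maximal antichain of $\bigcup_nB_n$. Then some good algebra contains all $B_n$ as complete subalgebras and has $A$ as a maximal antichain.

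*Proof.* Write $B_n=B(T_n)$. We build a labelled forest. For each $n$ and each node $s\in T_n$ lying in some $a\in A\cap B_n$, create a root labelled $s$.

Suppose a node above this root has label $\xi\in\Sigma(T_m)$, with $a\in\xi$. Take a remote presentation of $\xi$ by nodes $t_k\in a$ of $T_m$. By Lemma 14, we may assume that each $t_k$ has a preimage $\xi_k\in\Sigma(T_{m+1})$. Use this presentation as the step, and label the successors by the $\xi_k$.

For each $m$, the labels restrict to points of $K(T_m)$ on all but finitely many levels of each tree. Extending by limits to those levels gives a continuous map from the forest to $K(T_m)$. The dual homomorphisms are compatible, and they are complete by remoteness.

Every nonzero $b\in B_m$ meets some $a\in A$, so it belongs to the label of some root. Hence the homomorphisms are injective. Each tree of the forest lies inside the image of a member of $A$, so $A$ stays maximal. ∎

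The next lemma uses the nowhere dense ultrafilters of Baumgartner [Ba], in the manner of Błaszczyk and Shelah [BS].

**Lemma 17.** Good algebras add no Cohen reals.

*Proof.* An ultrafilter is *nowhere dense* if every map $f$ into $2^\omega$ has nowhere dense image on a large set. We make two observations.

First, suppose that the $\nu_i$ are nowhere dense and that $i\mapsto\lim_{\nu_i}f$ has nowhere dense image on a $\lambda$-large set. Then $f$ has nowhere dense image on a set in $\sum_\lambda\nu_i$. To see this, choose $\nu_i$-large sets whose images are nowhere dense and lie within $2^{-\#i}$ of their limits.

Second, suppose that the steps of $T$ are nowhere dense and $h:T\to2^\omega$ is continuous. Then each node is the root of a subtree with nowhere dense image. Build it level by level, keeping the image of the first $n$ levels nowhere dense as above. At stage $n$, choose a nonempty clopen subset of the $n$-th basic open set that misses this image, and keep all later values outside it.

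By induction on rank, good ultrafilters are nowhere dense. Rank $0$ is clear, and sums follow from the first observation. For a loop, put $h(t)=\lim_{w_t}f$. Use Lemma 4(b) to get $\lim_{\nu_t}f=h(t)$ for most $t$, and apply both observations.

Given a $B(T)$-name $\dot c$ for an element of $2^\omega$, let $h(t)(n)=1$ iff $t\in\|\dot c(n)=1\|$. Any subtree $S$ forces $\dot c\in\overline{h[S]}$. For densely many $S$, this set is nowhere dense. ∎

## 8. Proof of Theorem A

### Adding a homogeneous set

Let $T$ be a good forest, with a clock on each of its trees. Let $T^\sharp$ be the forest of nonempty finite sequences $e_0<\dots<e_n$ in $T$. At such a sequence, the step chooses the next term according to $w_{e_n}$. This forest is good.

The last-term map $T^\sharp\to T$ is continuous and onto, and loops contain all dense open sets. So it induces a complete embedding $B(T)\to B(T^\sharp)$.

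The following is a version of the familiar subsequence property of ultrafilter-Laver forcing; compare [Kh, Section 4].

**Lemma 18.** Let $(e_i)_{i<\omega}$ be generic for $B(T^\sharp)$, and let $g$ be a ground-model gauge on $T^\sharp$. There is $i_0$ such that, for $i_0\le i<j$, the gauge allows $e_j$ after every node ending in $e_i$. Consequently every infinite subsequence of $(e_i)$ is generic, and it induces the same filter on $B(T)$.

*Proof.* Only finitely many nodes of $T^\sharp$ end in $e$. Let $A_e\in w_e$ be the intersection of the sets that $g$ allows at them. The set $O_e=\{t:A_e\in w_t\}$ is an open neighbourhood of $e$.

At $(d_0,\dots,d_n)$, consider the intersection of the sets $A_{d_i}\cap O_{d_i}$ over those $i\le n$ with $d_n\in O_{d_i}$. This defines a gauge. If the generic follows it from $i_0$ on, then induction on $j$ gives $e_j\in A_{e_i}\cap O_{e_i}$ for $i_0\le i<j$. ∎

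### The construction

We build an increasing chain $(P_\alpha)_{\alpha<\omega_1}$ of good algebras with complete inclusions, and put $P=\bigcup_\alpha P_\alpha$. Start with any good algebra. Take the elements that are new at stage $\alpha$ from $\{\alpha\}\times\omega_1$, and fix a $\diamondsuit$-sequence $D_\delta\subseteq\delta\times\delta$. We arrange three things.

1. For cofinally many $\alpha$, we have $P_\alpha=B(T)$ and $P_{\alpha+1}=B(T^\sharp)$.
2. For every complete embedding $h:P_\alpha{\restriction}q\to P_\beta{\restriction}p$, there are $\gamma$ and a complete embedding $k:P_\beta{\restriction}p\to P_\gamma{\restriction}q$ such that $kh$ is the inclusion.
3. If $\delta$ is a limit and $D_\delta$ is a maximal antichain of $\bigcup_{\alpha<\delta}P_\alpha$, then it is maximal in $P_\delta$.

Proposition 16 handles all limit stages, including (3). A complete embedding is determined by its values on countably many generators, so (2) involves only $\aleph_1$ tasks. We treat them by bookkeeping. To treat $h$ at a stage $\gamma\ge\alpha,\beta$, amalgamate $P_\gamma{\restriction}q$ and $P_\beta{\restriction}p$ over $P_\alpha{\restriction}q$, obtaining $Q$. Then set $P_{\gamma+1}=Q\times P_\gamma{\restriction}(-q)$.

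The algebra $P$ is ccc, by Jensen's sealing argument. Let $A$ be a maximal antichain. Its projections to the ccc algebra $P_\alpha$ are predense. So there is a countable $A_\alpha\subseteq A$ such that each nonzero element of $P_\alpha$ meets a member of $A_\alpha$.

Choose a limit $\delta$ with $D_\delta=A\cap(\delta\times\delta)\supseteq\bigcup_{\alpha<\delta}A_\alpha$. By (3), $D_\delta$ is maximal in $P_\delta$, hence in $P$. So $A=D_\delta$ is countable.

Let $G\subseteq P$ be generic. Every real of $V[G]$ lies in some $V[G\cap P_\alpha]$. By Lemma 17, none is Cohen over $V$. None is random over $V$, because $\sigma$-centered forcing adds no random reals [BJ].

### Homogeneity

Let $\varphi(x)$ be a statement evaluated in $L(\mathbb R)$, with ordinal parameters and a real variable $x$.

**Lemma 19.** For each $P_\alpha$-name $\dot x$ for a real there is $C\in P_\alpha$ with the following property. For every $V$-generic filter $H\subseteq P_\alpha$ in $V[G]$,
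$$V[G]\models\varphi(\dot x^H)\iff C\in H.$$

*Proof.* First let $h:P_\alpha{\restriction}q\to P_\beta{\restriction}p$ be a complete embedding. Work in an outer model in which $\omega_1^V$ is countable. Apply (2) back and forth $\omega$ times, enlarging the codomains so that their indices are cofinal in $\omega_1^V$. This extends $h$ to an isomorphism $P{\restriction}q\to P{\restriction}p$. Both this isomorphism and its inverse are unions of complete embeddings lying in $V$.

Every antichain of $P$ in $V$ is contained in some $P_\gamma$. So the isomorphism matches $V$-generic filters with $V$-generic filters. The matched extensions have the same reals, hence the same $L(\mathbb R)$. Therefore
$$q\Vdash_P\varphi(\dot x)\iff p\Vdash_P\varphi(h\dot x).\tag{2}$$

Put $C=\bigvee\{q\in P_\alpha:q\Vdash_P\varphi(\dot x)\}$. Suppose $\varphi(\dot x^H)$ holds. The filter $H$ is determined by a real, so for large $\beta$ it has a $P_\beta$-name $\dot H$. Increasing $\beta$, choose $p\in G\cap P_\beta$ forcing that $\dot H$ is generic and that $\varphi(\dot x^{\dot H})$ holds.

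The map $h(b)=p\wedge\|b\in\dot H\|$ is a complete homomorphism. Let $q$ be least with $h(q)=p$. Then $q\in H$, and $h$ is injective below $q$. By (2), $q\le C$, so $C\in H$.

If $\varphi(\dot x^H)$ fails, the same argument gives $q\in H$ forcing $\neg\varphi(\dot x)$. Then $C\notin H$. ∎

### The Ramsey property

Let $\mathcal A\subseteq[\omega]^\omega$ belong to $L(\mathbb R)^{V[G]}$. Then $\mathcal A=\{m:\varphi(m,r)\}$ for some $\varphi$ as above and some real $r$. Choose $\alpha$ as in requirement 1 such that $r$ has a $P_\alpha$-name $\dot r$.

Let $(e_i)$ be the generic sequence for $P_{\alpha+1}=B(T^\sharp)$, and let $\dot m$ name $\{|e_i|:i\ge1\}$. Apply Lemma 19 to $(\dot m,\dot r)$, obtaining a clopen set $C\subseteq T^\sharp$. Let $g\in V$ be the gauge that preserves membership and non-membership in $C$. Take $i_0$ from Lemma 18, and put
$$H=\{|e_j|:j>i_0\}.$$

An infinite $m\subseteq H$ determines a subsequence, consisting of $e_{i_0}$ followed by the $e_j$ with $|e_j|\in m$. This subsequence is generic. It evaluates $\dot m$ as $m$ and $\dot r$ as $r$. It also follows $g$ at every step, so its filter contains $C$ iff the root $(e_{i_0})$ lies in $C$.

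By Lemma 19, whether $m\in\mathcal A$ is therefore independent of $m\in[H]^\omega$. This proves Theorem A. ∎

## 9. Proof of Theorem C

The idea comes from Brendle's theorem [Br] that adding a Mathias real makes $\mathfrak d=\omega_1$.

Suppose $\omega_1^{L[a]}=\omega_1$. All sets are Laver measurable, so by [BL, Theorem 4.1] there is a dominating real over every $L[a,x]$. By uniformization, there are $H$ and $g:[H]^\omega\to\omega^\omega$ such that $g(x)$ is dominating over $L[a,x]$. Since all sets are Ramsey, we can shrink $H$ to make $g$ continuous [ST, Proposition 2.2].

Let $R_k$ be the tree of finite increasing sequences from $H$ that have length at most $k$ or do not determine $g(\cdot)(k)$. These trees are well-founded. By DC, all their ranks lie below some $\alpha<\omega_1$. Fix an injection $c:\alpha\to\omega$ in $L[a]$.

Choose $x=\{x_0<x_1<\cdots\}\subseteq H$ recursively so that, for all $k\le n$:

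- if $x{\restriction}n\in R_k$, then $x_n>c(\operatorname{rank}_{R_k}(x{\restriction}n))$;
- otherwise, $x_n$ exceeds the value of $g(\cdot)(k)$ determined by $x{\restriction}n$.

Let $N(k)$ be the largest $m$ for which there is a sequence $\alpha>\beta_k>\dots>\beta_{m-1}$ with $c(\beta_n)<x_n$ for all $k\le n<m$. It exists by König's lemma, and $N\in L[a,x]$.

If $m$ is least with $x{\restriction}m\notin R_k$, then the ranks of the $x{\restriction}n$, for $k\le n<m$, form such a sequence. Hence $g(x)(k)<x_m\le x_{N(k)}$ for every $k$. So $g(x)$ is bounded by a function in $L[a,x]$, a contradiction.

Since $\omega_1$ is regular under DC, it follows that $\omega_1$ is inaccessible in $L$. ∎

## References

- [Ba] J. Baumgartner, *Ultrafilters on ω*, J. Symbolic Logic 60 (1995).
- [BJ] T. Bartoszyński and H. Judah, *Set Theory: On the Structure of the Real Line*, A K Peters, 1995.
- [BL] J. Brendle and B. Löwe, *Solovay-type characterizations for forcing-algebras*, J. Symbolic Logic 64 (1999); arXiv:math/9703203.
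- [Br] J. Brendle, *Combinatorial properties of classical forcing notions*, Ann. Pure Appl. Logic 73 (1995).
- [BS] A. Błaszczyk and S. Shelah, *Regular subalgebras of complete Boolean algebras*, J. Symbolic Logic 66 (2001).
- [DK] S. Dialiatsis and Y. Khomskii, *Combinatorial properties of the Raisonnier filter*, arXiv:2602.23340.
- [Fr] Z. Frolík, *Sums of ultrafilters*, Bull. Amer. Math. Soc. 73 (1967).
- [JS] J. Ihoda (H. Judah) and S. Shelah, *$\Delta^1_2$-sets of reals*, Ann. Pure Appl. Logic 42 (1989).
- [Ju] J. Ihoda (H. Judah), *$\Sigma^1_2$-sets of reals*, J. Symbolic Logic 53 (1988).
- [Kh] Y. Khomskii, *Filter-Laver measurability*, arXiv:1612.04170.
- [Lo] A. Louveau, *Une méthode topologique pour l'étude de la propriété de Ramsey*, Israel J. Math. 23 (1976).
- [Ma] A. R. D. Mathias, *Happy families*, Ann. Math. Logic 12 (1977).
- [Ra] J. Raisonnier, *A mathematical proof of S. Shelah's theorem on the measure problem and related results*, Israel J. Math. 48 (1984).
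- [Sh] S. Shelah, *Can you take Solovay's inaccessible away?*, Israel J. Math. 48 (1984).
- [ST] D. Schrittesser and A. Törnquist, *The Ramsey property implies no mad families*, Proc. Natl. Acad. Sci. USA 116 (2019); arXiv:1904.05824.
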